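\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wt}{\widetilde}
\newcommand{\sign}{\operatorname{sign}^{(2)}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title{Links that are not concordant to homology boundary links}
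\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct links in $S^3$ with vanishing Milnor invariants that are not topologically concordant to any homology boundary link. More precisely, for every $m\geq 2$ and $d\geq 1$ we find an $m$-component link that can be completed to a homology boundary link by adding $d$ components, while fewer components do not suffice for any link concordant to it. The links can be taken arbitrarily deep in the solvable filtration, and there are analogous examples in every odd dimension. They arise from a slice link by surgery along a framed link with a prescribed equivariant linking matrix.
\end{abstract}

\maketitle

Links in this paper consist of oriented, locally flat spheres of codimension two in a sphere, and concordances are locally flat. Milnor's invariants~\cite{Mil} of a link in $S^3$ are concordance invariants that vanish on boundary links. Cochran and Orr~\cite{CO} showed that a link on which they all vanish need not be concordant to a boundary link; see also~\cite{Liv,GL,LevEta}. Their examples lie in a larger class with vanishing Milnor invariants, Smythe's \emph{homology boundary links}~\cite{Smy}. The natural question then became the following.
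\begin{quote}
\emph{Is every link with vanishing Milnor invariants concordant to a homology boundary link?}
\end{quote}
The word ``concordant'' is essential, since there are ribbon links that are not homology boundary links~\cite{Hil}. Davis, Harvey and Park~\cite{DHP} record the question as open. They prove that every homology boundary link agrees with a boundary link modulo the $0.5$ term of the solvable filtration, they suggest a route towards a counterexample, and they find highly solvable homology boundary links that are not concordant to boundary links.

This paper answers the question in the negative. Here is the idea in informal terms. We write down the group of a slice disc exterior for which a twisted Alexander module of a finite cover has torsion that no homology cobordism can remove. The corresponding module of a free group has no torsion. We then modify the slice link by a surgery that makes this torsion visible to $L^2$-signatures.

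The resulting links are sublinks of homology boundary links, a class studied by Cochran~\cite{Coc} and Levine~\cite{LevClosure}. We determine exactly how many components must be added to them, even after a concordance, and this number can be any positive integer.

\section{Statement of results}\label{sec:results}

We write $E_L$ for the exterior of a link $L\subset S^{n+2}$ and $M_L$ for the closed manifold obtained by surgery on all of its components, with the zero framing when $n=1$.

\begin{definition}
An $m$-component link $L$ is a \emph{homology boundary link} if $\pi_1(E_L)$ surjects onto a free group of rank $m$.
\end{definition}

\subsection{Links in the $3$-sphere}
We recall the solvable filtration of~\cite{COT}, in the form given in~\cite{DMOP}. A link $L\subset S^3$ with zero linking numbers is \emph{$h$-solvable} if $M_L$ bounds a smooth $4$-manifold $T$ with the following two properties. First, $H_1(M_L)\to H_1(T)$ is an isomorphism. Second, $H_2(T)$ has a basis of embedded surfaces with trivial normal bundles, arranged in disjoint pairs that each meet transversely in one point, whose fundamental groups map into the derived subgroup $\pi_1(T)^{(h)}$.

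\begin{theorem}\label{thm:main}
Fix integers $m\geq 2$, $d\geq 1$ and $h\geq 1$. There is an $m$-component link $L\subset S^3$ such that
\begin{enumerate}
\item $L$ is a sublink of a homology boundary link with $m+d$ components;
\item $L$ is not concordant to a sublink of any homology boundary link with fewer than $m+d$ components;
\item $L$ is $h$-solvable.
\end{enumerate}
\end{theorem}

The Milnor invariants of a sublink are among those of the whole link, so (1) implies that they vanish for $L$. Thus the case $d=1$ already settles the question above.

\begin{corollary}
For every $m\geq 2$ there is an $m$-component link in $S^3$ whose Milnor invariants all vanish and which is not concordant to a homology boundary link.
\end{corollary}

\begin{remark}
Some comments on the theorem and on the origin of the methods are in order.
\begin{itemize}
\item The links are built with the realisation scheme of Conway, Piccirillo and Powell~\cite[Section~5]{CPP}. To obtain a $4$-manifold with fundamental group $\Z$ and a given Hermitian form, they adjust the equivariant linking matrix of a framed link by band sums with meridians, and glue the trace of the surgery to a homotopy circle. We carry this out over a nonabelian group ring, with a slice disc exterior in the role of the homotopy circle. The underlying clasp move goes back to Levine~\cite{LevPoly}.
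\item The $L^2$-signatures are those of Cochran, Orr and Teichner~\cite{COT}, which were applied to links by Harvey~\cite{Har}. The use of covers of prime power degree in link concordance follows~\cite{CO,LevEta,Cha}. The idea of fixing a finite set of iterated commutators of which at least one must survive is taken from Cochran and Teichner~\cite{CT}.
\item The new ingredient is a group-theoretic statement, Theorem~\ref{thm:algebra}. It supplies two coefficient systems that agree at one end of a hypothetical concordance and have different signatures at the other.
\end{itemize}
\end{remark}

\subsection{Links of higher dimension}
Milnor's invariants give no obstruction for links of dimension greater than one, so there the question is whether every link is concordant to a homology boundary link. In odd dimensions the answer is again no.

\begin{theorem}\label{thm:high}
Let $n\geq 3$ be odd, and let $m\geq 2$ and $d\geq 1$. There is a smooth $m$-component link $L\subset S^{n+2}$ that satisfies $(1)$ and $(2)$ of Theorem~\ref{thm:main}.
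\end{theorem}

\subsection*{Organisation}
Section~\ref{sec:technical} states two technical theorems, one algebraic and one geometric, and deduces Theorem~\ref{thm:main} from them. Section~\ref{sec:prelim} gathers facts about twisted homology and signatures. The technical theorems are proved in Sections~\ref{sec:algebra} and~\ref{sec:realisation}. Section~\ref{sec:high} proves Theorem~\ref{thm:high}, and Section~\ref{sec:questions} lists what remains open.

\subsection*{Conventions}
Manifolds are compact and oriented, and topological unless we say that they are smooth. Basepoints, and paths between them, are fixed and omitted from the notation. Homology is integral unless coefficients are shown, and $[g,b]=gbg^{-1}b^{-1}$. A group is \emph{PTFA} if it has a finite normal series with torsion-free abelian quotients.

We fix $m\geq 2$, $d\geq 1$ and a prime $p>2d+1$, and we set $\zeta=e^{2\pi\sqrt{-1}/p}$. If a group $A$ comes with an epimorphism $\epsilon\colon A\to\Z$, then $\wt A:=\epsilon^{-1}(p\Z)$. Likewise $\wt X$ denotes the corresponding $p$-fold cyclic cover of a space $X$.

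\section{The main technical statements}\label{sec:technical}

We begin with the group on which the whole paper is based.

\begin{construction}\label{cons:group}
Let $F$ be the free group on $x_1,\dots,x_m$. Write $x=x_1$, $y=x_2$ and $y_l=x^lyx^{-l}$ for $l\in\Z$. Define
\begin{equation}\label{eq:G}
G=\big\langle x_1,\dots,x_m,a_1,\dots,a_d \ \big|\ xa_ix^{-1}=a_i^2\,[y_0,y_i]\ \text{ for } i=1,\dots,d\big\rangle .
\end{equation}
The $i$-th relation abelianises to $a_i=0$. Hence the inclusion of the wedge of the circles $x_1,\dots,x_m$ into the presentation complex is a homology equivalence. In particular $H_1(F)\cong H_1(G)$ and $H_2(G)=0$. Let $\epsilon\colon G\to\Z$ send $x$ to $1$ and the other generators to $0$.

Fix a finite generating set $\cS$ for $\wt G$ and define finite sets $\cE_h\subset \wt G^{(h)}$ by
\[
\cE_1=\{[x^p,g] \mid g\in\cS\},\qquad
\cE_{h+1}=\{[\eta,g\eta g^{-1}] \mid \eta\in\cE_h,\ g\in\cS\}.
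\]
\end{construction}

The next definition records the algebraic trace that a concordance leaves behind.

\begin{definition}
A \emph{$k$-comparison} is a diagram $G\to\Pi\leftarrow P$ of finitely presented groups in which both maps induce isomorphisms on $H_1$, the group $H_2(\Pi)$ vanishes, and $P$ has a presentation with $m+k$ generators and $k$ relators.
\end{definition}

The isomorphisms on $H_1$ transport $\epsilon$ to $\Pi$ and to $P$, so a $k$-comparison restricts to a diagram $\wt G\to\wt\Pi\leftarrow\wt P$. We use the same symbol for a map defined on $\wt\Pi$ and for its pullbacks to $\wt G$ and $\wt P$.

\begin{theorem}\label{thm:algebra}
Let $G\to\Pi\leftarrow P$ be a $k$-comparison with $k<d$, and let $h\geq 1$. There are a PTFA group $\Gamma$ and homomorphisms $\psi_0,\psi_1\colon\wt\Pi\to\Gamma$ such that
\begin{enumerate}
\item $\psi_0$ and $\psi_1$ agree on $\wt P$;
\item $\psi_0(\wt G^{(h)})=1$ and $\psi_1(\wt G^{(h+1)})=1$;
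\item $\psi_1(\eta)\neq 1$ for some $\eta\in\cE_h$.
\end{enumerate}
When $h=1$, one can also arrange that $\psi_0(y_0y_1\cdots y_{p-1})=1$.
\end{theorem}

The last sentence is only needed for Theorem~\ref{thm:high}. Our second technical statement provides a link whose signatures tell $\psi_0$ and $\psi_1$ apart. The $L^2$-signature $\sigma^{(2)}$ is recalled in Subsection~\ref{sub:signatures}.

\begin{theorem}\label{thm:realisation}
For every $h\geq1$ there are an $m$-component link $L\subset S^3$ and a smooth $4$-manifold $T$ with $\partial T=M_L$ and $\pi_1(T)=G$ such that
\begin{enumerate}
\item $L$ is a sublink of a homology boundary link with $m+d$ components;
\item $H_1(M_L)\to H_1(T)$ is an isomorphism, and $L$ is $h$-solvable;
\item if $\Gamma$ is PTFA and $\psi\colon\wt G\to\Gamma$ is a homomorphism, then $\sigma^{(2)}(\wt T,\psi)=0$ if and only if $\psi(x^l\eta x^{-l})=1$ for all $\eta\in\cE_h$ and $0\leq l<p$.
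\end{enumerate}
\end{theorem}

The following lemma, valid in every dimension, connects the two theorems.

\begin{lemma}\label{lem:comparison}
Let $L\subset S^{n+2}$ be an $m$-component link. Let $T$ be a manifold with $\partial T=M_L$ and $\pi_1(T)=G$ such that $H_1(M_L)\to H_1(T)$ is an isomorphism. Suppose that $L$ is concordant to a sublink $L'$ of a homology boundary link with $m+k$ components. Then there are a homology cobordism $W$ from $M_L$ to $M_{L'}$, a $k$-comparison $G\to\Pi\leftarrow P$, and a homomorphism $\pi_1(T\cup W)\to\Pi$ that extends $G\to\Pi$ and whose restriction to $\pi_1(M_{L'})$ factors through $P\to\Pi$.
\end{lemma}

\begin{proof}
Surgery along the concordance gives $W$. Let $J\supset L'$ be the homology boundary link and let $f$ be an epimorphism from $\pi_1(E_J)$ to the free group of rank $m+k$. It induces an isomorphism on $H_1$.

When $n=1$, the map $f$ kills the longitudes. Indeed, if $\mu$ and $\ell$ are the meridian and longitude of a component, then $f(\mu)$ is primitive in homology and so generates its own centraliser. Therefore $f(\ell)=f(\mu)^e$ for some $e$, and $e=0$ because $\ell$ is homologous to a combination of the other meridians.

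Let $P$ be the quotient of the free group by the images of the $k$ meridians of $J\setminus L'$. In every dimension $f$ descends to a map $\pi_1(M_{L'})\to P$ that induces an isomorphism on $H_1\cong\Z^m$. The presentation complex of $P$ has Euler characteristic $1-m$, so $H_2(P)=0$.

Put $Y=T\cup W$. Attach to $Y$ the mapping cylinder of $M_{L'}\to K(P,1)$, call the result $X$, and set $\Pi=\pi_1(X)$. This group is finitely presented. The inclusion $T\subset Y$ is a homology equivalence, and $H_1(M_{L'})$ maps isomorphically to both $H_1(Y)$ and $H_1(P)$. The Mayer--Vietoris sequence now shows that $G\to\Pi$ and $P\to\Pi$ induce isomorphisms on $H_1$, and that $H_2(T)\to H_2(X)$ is onto. Hence $H_2(T)\to H_2(\Pi)$ is onto. This map factors through $H_2(G)=0$, so $H_2(\Pi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorems~\ref{thm:algebra} and~\ref{thm:realisation}]
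Take $L$ and $T$ from Theorem~\ref{thm:realisation}. Only the second assertion needs proof. If it fails, then Lemma~\ref{lem:comparison} gives a homology cobordism $W$ and a $k$-comparison with $k<d$. Put $Y=T\cup W$ and pull the homomorphisms $\psi_0,\psi_1$ of Theorem~\ref{thm:algebra} back to $\pi_1(\wt Y)$. They agree on $\pi_1(\partial\wt Y)$, so Proposition~\ref{prop:signature} below gives
\[
\sigma^{(2)}(\wt T,\psi_0)=\sigma^{(2)}(\wt T,\psi_1).
\]
The subgroup $\wt G^{(h)}$ is normal in $G$ and contains $\cE_h$, so the left hand side is zero by Theorem~\ref{thm:realisation}(3). The same statement shows that the right hand side is nonzero, a contradiction.
\end{proof}

\section{Twisted homology and signatures}\label{sec:prelim}

The material in this section is standard. We include the short arguments so as to have the statements in the exact form in which they are used.

\subsection{Twisted homology}
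Given a group $A$ and a ring homomorphism $\Z[A]\to R$, we write $H_*(A;R)$ for the homology of $R\otimes_{\Z[A]}C_*$, where $C_*$ is a free resolution of $\Z$. We use the same notation for spaces and pairs. If $V$ is a left $R$-module, then $H^1(A;V)$ is the group of \emph{cocycles}, that is maps $U\colon A\to V$ with $U(gb)=U(g)+gU(b)$, modulo the \emph{principal} cocycles $g\mapsto (g-1)w$ with $w\in V$. Every cocycle satisfies
\begin{align}
U(gbg^{-1})&=(1-gbg^{-1})U(g)+gU(b),\label{eq:conj}\\
U([g,b])&=(1-b)U(g)+(g-1)U(b),\label{eq:comm}
\end{align}
where~\eqref{eq:comm} assumes that the actions of $g$ and $b$ on $V$ commute.

For $\alpha\in\C^\times$, let $\C_\alpha$ denote $\C$ with the action $g\mapsto\alpha^{\epsilon(g)}$. Shapiro's lemma gives a natural isomorphism
\begin{equation}\label{eq:shapiro}
H_*(\wt A;\C_\alpha)\cong\bigoplus_{j=0}^{p-1}H_*(A;\C_{\alpha\zeta^j}),
\end{equation}
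and similarly for spaces and pairs.

If $\Gamma$ is PTFA, then $\C[\Gamma]$ is an Ore domain~\cite[Section~2]{COT}, and we write $\cK$ for its skew field of fractions. A theorem of Strebel~\cite{Str} states that a homomorphism of free $\C[\Gamma]$-modules is injective if it becomes injective on applying $\C\otimes_{\C[\Gamma]}-$.

\begin{definition}
Let $\Bbbk$ be $\Z$ or $\C$, let $H$ be a group and let $\F$ be a skew field. A ring homomorphism $\Bbbk[H]\to\F$ is \emph{admissible} if every square matrix over $\Bbbk[H]$ that augments to the identity becomes invertible over $\F$.
\end{definition}

\begin{lemma}\label{lem:admissible}
The following homomorphisms are admissible.
\begin{enumerate}
\item The map $\Z[H]\to\C$ given by a character whose values are $p^2$-th roots of unity.
\item The map $\Z[t^{\pm1}]\to\C$ given by $t\mapsto 2\zeta^j$, where $0<j<p$.
\item Any injective homomorphism $\C[H]\to\F$, where $H$ is PTFA.
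\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the determinant is congruent to $1$ modulo the nonunit $1-\xi$ of $\Z[\xi]$, where $\xi$ is a primitive $p^2$-th root of unity. In (2), the determinant is a power of $t$ times a polynomial $f$ with $f(1)=1$. Then $f(2\zeta^j)$ is congruent to $1$ modulo $1-2\zeta^j$, which has norm $2^p-1$ and so is a nonunit of $\Z[\zeta]$. In (3), Strebel's theorem shows that the matrix is invertible over the skew field of fractions of $\C[H]$, and this skew field embeds in $\F$.
\end{proof}

The next lemma is the usual chain contraction argument; compare~\cite{LevEta} and~\cite[Section~2]{COT}.

\begin{lemma}\label{lem:contraction}
Let $\Bbbk[H]\to\F$ be admissible. Let $C$ be a nonnegative chain complex of free $\Bbbk[H]$-modules that is finitely generated in degrees at most $r$. If $H_i(\Bbbk\otimes C)=0$ for $i\leq r$, then $H_i(\F\otimes C)=0$ for $i\leq r$.
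\end{lemma}

\begin{proof}
Choose a chain contraction of $\Bbbk\otimes C$ in degrees at most $r$ and lift it to maps $D\colon C_i\to C_{i+1}$. For $i\leq r$, the endomorphism $\partial D+D\partial$ of $C_i$ augments to the identity, so it is injective on $\F\otimes C_i$. It carries cycles to boundaries. As $\F\otimes C_i$ has finite dimension, every cycle is a boundary.
\end{proof}

Call a homomorphism $A\to B$ of finitely presented groups \emph{$2$-connected over $\Bbbk$} if it induces an isomorphism on $H_1(-;\Bbbk)$ and a surjection on $H_2(-;\Bbbk)$.

\begin{corollary}\label{cor:local}
The following statements hold.
\begin{enumerate}
\item Let $A\to B$ be $2$-connected over $\Bbbk$, let $B\to H$ be a homomorphism, and let $\Bbbk[H]\to\F$ be admissible. Then $A\to B$ induces an isomorphism on $H_1(-;\F)$ and a surjection on $H_2(-;\F)$. Every cocycle $A\to\F$ is the pullback of a cocycle $B\to\F$.
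\item If $A\to B$ is $2$-connected over $\Z$ and $\epsilon\colon B\to\Z$ is onto, then $\wt A\to\wt B$ is $2$-connected over $\C$.
\item Let $(X,X')$ be homotopy equivalent to a connected finite CW pair with $H_*(X,X')=0$, and let $\epsilon\colon\pi_1(X)\to\Z$ be onto. Then $H_*(\wt X,\wt X';\cK)=0$ for every homomorphism from $\pi_1(\wt X)$ to a PTFA group.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Lemma~\ref{lem:contraction} with $r=2$ to the algebraic mapping cone. By duality the map on $H^1(-;\F)$ is an isomorphism, and principal cocycles always extend. Statement (2) follows from (1), Lemma~\ref{lem:admissible}(1) and~\eqref{eq:shapiro}. In (3), the same reasoning gives $H_*(\wt X,\wt X';\C)=0$, and then Lemmas~\ref{lem:admissible}(3) and~\ref{lem:contraction} apply.
\end{proof}

\subsection{$L^2$-signatures}\label{sub:signatures}
Let $\Gamma$ be PTFA. A Hermitian $r\times r$ matrix $A$ over $\C[\Gamma]$ acts on $\ell^2(\Gamma)^r$. Its $L^2$-signature $\sign(A)\in[-r,r]$ is the von Neumann dimension of the positive spectral subspace minus that of the negative one. The \emph{trace} of an element of $\C[\Gamma]$ is its coefficient at the identity.

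\begin{lemma}\label{lem:trace}
If $\sign(A)=r$, then every diagonal entry of $A$ has positive trace.
\end{lemma}

\begin{proof}
The hypothesis says that $A$ is positive and injective. Hence $\langle Ae,e\rangle>0$ for each standard basis vector $e$, and these numbers are the traces in question.
\end{proof}

The $L^2$-signature extends to Hermitian forms over $\cK$, and it defines a homomorphism on their Witt group. For a $4$-manifold $N$ and a homomorphism $\psi\colon\pi_1(N)\to\Gamma$, we let $\sigma^{(2)}(N,\psi)$ be the $L^2$-signature of the intersection form on $H_2(N;\cK)$. It is additive when manifolds over $\Gamma$ are glued along boundary components, and it equals the ordinary signature when $N$ is closed. For these facts, in the topological category, see~\cite[Section~5]{COT}. The value is unchanged when $\Gamma$ is enlarged, so one can always pass to a countable subgroup.

\begin{proposition}\label{prop:signature}
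Let $Y=T\cup W$ be a $4$-manifold as in Lemma~\ref{lem:comparison} and let $\Gamma$ be PTFA. If $\psi_0,\psi_1\colon\pi_1(\wt Y)\to\Gamma$ agree on $\pi_1(\partial\wt Y)$, then $\sigma^{(2)}(\wt T,\psi_0)=\sigma^{(2)}(\wt T,\psi_1)$.
\end{proposition}

\begin{proof}
Corollary~\ref{cor:local}(3) shows that $\wt T$ and $\wt Y$ have the same intersection form over $\cK$, for either coefficient system. The boundary of $\wt Y$ is connected, since $H_1(\partial Y)\cong H_1(Y)$. Therefore $\psi_0$ and $\psi_1$ combine to a homomorphism on the fundamental group of the double $\wt Y\cup-\wt Y$. The $L^2$-signature of the double is $\sigma^{(2)}(\wt Y,\psi_0)-\sigma^{(2)}(\wt Y,\psi_1)$. It also equals the ordinary signature of the double, which is zero.
\end{proof}

\section{Proof of Theorem~\ref{thm:algebra}}\label{sec:algebra}

Fix a $k$-comparison $G\to\Pi\leftarrow P$ with $k<d$. The maps $F\to G$, $G\to\Pi$ and $P\to\Pi$ are $2$-connected over $\Z$. By Corollary~\ref{cor:local}(2), the maps
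\begin{equation}\label{eq:covers}
\wt F\to\wt G\to\wt\Pi\leftarrow\wt P
\end{equation}
are $2$-connected over $\C$.

\subsection{Plan}
We work with homology over the discrete valuation ring $\cO=\C[[s]]$, twisted by a character that we now define. The group $\wt F$ is freely generated by $x^p$ and the $x^lx_jx^{-l}$ with $0\leq l<p$ and $j\geq2$. Let $v'\colon\wt F\to\Q$ send $y_0$ to $1$, $y_1$ to $-1$, and the remaining free generators to $0$. By~\eqref{eq:covers} it extends uniquely to a homomorphism $v'\colon\wt\Pi\to\Q$. Set
\[
v=v'+\sqrt2\,\epsilon,\qquad \theta\colon\wt\Pi\to\cO^\times,\quad \theta(g)=2^{\epsilon(g)}\exp(s\,v(g)).
\]
Let $H$ be the image of $\theta$. The real number $v(g)$ determines $\epsilon(g)$, so $H\cong v(\wt\Pi)$ is free abelian. Moreover $\C[H]\to\cO$ is injective, because exponentials with distinct exponents are linearly independent.

Let $A$ be one of $\wt G$, $\wt\Pi$ and $\wt P$, acting on $\cO$ through $\theta$. Then $\cO/(s)=\C_2$ as an $A$-module, and $H_1(A;\cO)$ is finitely generated over $\cO$. If $\epsilon(g)=p$, then $\theta(g)-1$ is a unit, so $H_0(A;\cO)=0$. For every $\cO$-module $V$, the universal coefficient theorem therefore gives an isomorphism
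\begin{equation}\label{eq:uct}
H^1(A;V)\cong\operatorname{Hom}_\cO(H_1(A;\cO),V),
\end{equation}
natural in $A$ and $V$. The proof has four steps.
\begin{itemize}
\item Step 1: The torsion of $H_1(\wt P;\cO)$ is generated by $k$ elements.
\item Step 2: The torsion of $H_1(\wt G;\cO)$ imposes $d$ independent conditions on a family of cocycles that extend to $\wt\Pi$.
\item Step 3: Hence the image of $H_1(\wt G;\cO)$ in $H_1(\wt\Pi;\cO)$ is not contained in that of $H_1(\wt P;\cO)$. This gives the theorem for $h=1$.
\item Step 4: Pass from $h$ to $h+1$.
\end{itemize}

\subsection{Step 1: an upper bound on the torsion coming from $P$}

\begin{lemma}\label{lem:P}
The torsion submodule of $H_1(\wt P;\cO)$ is generated by at most $k$ elements, and it contains the kernel of $H_1(\wt P;\cO)\to H_1(\wt\Pi;\cO)$.
\end{lemma}

\begin{proof}
The presentation complex of $P$ has Euler characteristic $1-m$ and first Betti number $m$, so $H_2(P)=0$. Thus there is a map $F\to P$ that is $2$-connected over $\Z$. By Lemma~\ref{lem:admissible}(2) and Corollary~\ref{cor:local}(1), we have $H_2(P;\C_{2\zeta^j})=0$ for $0<j<p$. Since $P$ has $k$ relators, $\dim H_2(P;\C_2)\leq k$. It follows from~\eqref{eq:shapiro} that $\dim H_2(\wt P;\C_2)\leq k$. This vector space surjects onto $\operatorname{Tor}_1^{\cO}(H_1(\wt P;\cO),\cO/(s))$, whose dimension is the number of cyclic torsion summands of $H_1(\wt P;\cO)$. This proves the first assertion.

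The inclusion $\C[H]\subset\C((s))$ is admissible by Lemma~\ref{lem:admissible}(3). So by Corollary~\ref{cor:local}(1), the map in the second assertion becomes an isomorphism once $s$ is inverted, and its kernel is torsion.
\end{proof}

\subsection{Step 2: a lower bound on the torsion coming from $G$}
For $0<j<p$, let $u_j\colon G\to\C_{2\zeta^j}$ be the cocycle with $u_j(y)=1$ that vanishes on the other generators in~\eqref{eq:G}. It is well defined: on the free group it is additive on $\ker\epsilon$, so it vanishes on both sides of each relation. By~\eqref{eq:conj},
\[
u_j(y_l)=2^l\zeta^{jl}.
\]
On $\wt G$, all the $u_j$ take values in the same module $\C_2$. So for $c=(c_1,\dots,c_{p-1})\in\C^{p-1}$ we can form the cocycle $u_c=\sum_jc_ju_j$ on $\wt G$. Through~\eqref{eq:uct} it defines a homomorphism $H_1(\wt G;\cO)\to\cO/(s)$.

\begin{lemma}\label{lem:G}
The vectors $c$ for which $u_c$ vanishes on the torsion of $H_1(\wt G;\cO)$ form a subspace of codimension at least $d$ in $\C^{p-1}$.
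\end{lemma}

\begin{proof}
Suppose that $u_c$ vanishes on the torsion. Then it factors through a free module, so it lifts to a homomorphism to $\cO$. By~\eqref{eq:uct} there is a cocycle $U\colon\wt G\to\cO$ whose reduction modulo $s$ is cohomologous to $u_c$. After adding a principal cocycle, we may assume that the reduction equals $u_c$.

Fix $i\in\{1,\dots,d\}$ and put $b_l=x^la_ix^{-l}$. Conjugating the $i$-th relation gives
\[
b_{l+1}=b_l^2\,[y_l,y_{l+i}],\qquad b_p=x^pb_0x^{-p}
\]
in $\wt G$. These equations imply that $v(b_0)=v(b_p)=2^pv(b_0)$. Hence $v(b_l)=0$ and $\theta(b_l)=1$ for $0\leq l\leq p$. Applying $U$ to them, we find that $U(b_{l+1})=2U(b_l)+U([y_l,y_{l+i}])$ and $U(b_p)=\theta(x^p)U(b_0)$. Therefore
\begin{equation}\label{eq:relation}
(\theta(x^p)-2^p)\,U(b_0)=\sum_{l=0}^{p-1}2^{p-1-l}\,U([y_l,y_{l+i}]).
\end{equation}
Both factors on the left are divisible by $s$, the second because $u_c(a_i)=0$. On the right, \eqref{eq:comm} gives
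\[
U([y_l,y_{l+i}])\equiv s\big(v(y_l)u_c(y_{l+i})-v(y_{l+i})u_c(y_l)\big)\pmod{s^2}.
\]
The number $v(y_l)$ depends only on $l$ modulo $p$, and $\sum_{l=0}^{p-1}v(y_l)\zeta^{jl}=1-\zeta^j$. Taking the coefficient of $s$ in~\eqref{eq:relation} and dividing by $2^{p-1}$, we obtain
\begin{equation}\label{eq:linear}
\sum_{j=1}^{p-1}c_j\,(1-\zeta^j)\,\big(2^i\zeta^{ij}-\zeta^{-ij}\big)=0\qquad\text{for } i=1,\dots,d.
\end{equation}
The Vandermonde matrix $(\zeta^{ij})_{1\leq i,j\leq p-1}$ is invertible, the residues $\pm1,\dots,\pm d$ are distinct and nonzero modulo $p$, and $1-\zeta^j\neq0$. So the $d$ equations in~\eqref{eq:linear} are linearly independent.
\end{proof}

\subsection{Step 3: the case $h=1$}
Consider the $\cO$-module
\[
V=\coker\big(H_1(\wt P;\cO)\to H_1(\wt\Pi;\cO)\big).
\]

\begin{proposition}\label{prop:nonzero}
The natural map $H_1(\wt G;\cO)\to V$ is nonzero.
\end{proposition}

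\begin{proof}
By Lemma~\ref{lem:admissible}(2) and Corollary~\ref{cor:local}(1), each $u_j$ extends to a cocycle on $\Pi$. Thus $u_c$ extends to a homomorphism $H_1(\wt\Pi;\cO)\to\cO/(s)$ that depends linearly on $c$. Let $C\subset\C^{p-1}$ be the subspace of those $c$ for which this extension kills the image of the torsion of $H_1(\wt P;\cO)$. By Lemma~\ref{lem:P}, the codimension of $C$ is at most $k$.

Suppose that the map in the statement is zero, and let $z\in H_1(\wt G;\cO)$ be a torsion element. Its image in $H_1(\wt\Pi;\cO)$ is also the image of some $z'\in H_1(\wt P;\cO)$. A nonzero multiple of $z'$ maps to zero, so $z'$ is torsion by Lemma~\ref{lem:P}. Hence $u_c(z)=0$ for all $c\in C$. By Lemma~\ref{lem:G}, the codimension of $C$ is then at least $d$. This contradicts $k<d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebra} for $h=1$]
Use~\eqref{eq:uct} to represent the projection $H_1(\wt\Pi;\cO)\to V$ by a cocycle $U\colon\wt\Pi\to V$. Its pullback to $\wt P$ is principal, so after subtracting a principal cocycle we may assume that $U$ vanishes on $\wt P$. By Proposition~\ref{prop:nonzero}, its pullback to $\wt G$ is not principal.

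Since $V$ is a complex vector space and $H$ is free abelian, $\Gamma=V\rtimes H$ is PTFA. Define
\[
\psi_0(g)=(0,\theta(g)),\qquad\psi_1(g)=(U(g),\theta(g)).
\]
These homomorphisms agree on $\wt P$. The first has abelian image and the second has metabelian image, which gives (2). Both $\epsilon$ and $v$ vanish on $y_0y_1\cdots y_{p-1}$, so $\psi_0$ kills this element.

Finally, suppose that $\psi_1([x^p,g])=1$ for all $g\in\cS$. By~\eqref{eq:comm}, we then have $U(g)=(\theta(g)-1)w$ for all $g\in\cS$, where $w=(\theta(x^p)-1)^{-1}U(x^p)$. This makes $U$ principal on $\wt G$, which it is not. So (3) holds.
\end{proof}

\subsection{Step 4: moving down the derived series}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm:algebra}]
Suppose that $\Gamma,\psi_0,\psi_1$ satisfy (1)--(3) for $h$, and pick $\eta\in\cE_h$ with $\psi_1(\eta)\neq1$. Let $\cK$ be the skew field of fractions of $\C[\Gamma]$.

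First let all groups act on $\cK$ through $\psi_1$. The free group $\wt F$ has rank at least two, so it admits a cocycle to $\cK$ that is not principal. By~\eqref{eq:covers} and Corollary~\ref{cor:local}(1), this extends to a cocycle $U_1\colon\wt\Pi\to\cK$, which is then not principal on $\wt G$. As $\psi_1(\eta)-1$ is invertible, we can subtract a principal cocycle to arrange that $U_1(\eta)=0$. There is still some $g\in\cS$ with $U_1(g)\neq0$. Put $\eta'=g\eta g^{-1}$. By (2), the elements $\psi_1(\eta)$ and $\psi_1(\eta')$ commute, so~\eqref{eq:comm} and~\eqref{eq:conj} give
\begin{equation}\label{eq:survive}
U_1([\eta,\eta'])=(\psi_1(\eta)-1)(1-\psi_1(\eta'))\,U_1(g)\neq0 .
\end{equation}

Now let the groups act through $\psi_0$. By (1), the pullback of $U_1$ to $\wt P$ is a cocycle for this action too. By Corollary~\ref{cor:local}(1), it extends to a cocycle $U_0\colon\wt\Pi\to\cK$ for $\psi_0$.

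The group $\cK\rtimes\Gamma$ is PTFA, and the homomorphisms $(U_0,\psi_0)$ and $(U_1,\psi_1)$ from $\wt\Pi$ to it agree on $\wt P$. They satisfy (2) for $h+1$ because the additive group of $\cK$ is abelian. They satisfy (3) for $h+1$ by~\eqref{eq:survive}, since $[\eta,\eta']\in\cE_{h+1}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:realisation}}\label{sec:realisation}

\subsection{Plan}
The construction has three steps.
\begin{itemize}
\item Step 1: Realise $G$ as the group of the exterior $Z$ of slice discs for a link $R$.
\item Step 2: Find a framed Hopf link in the complement of $R$ with a prescribed equivariant linking matrix. Surgery on it turns $R$ into $L$, and $T$ is the union of $Z$ and the trace.
\item Step 3: Read off the solvability of $L$ and the signatures of $\wt T$ from the matrix.
\end{itemize}

We use one general position fact twice. Let $R$ be a link in a $3$-manifold. If an embedded graph in the complement of $R$ is homotopic in the $3$-manifold to a second embedded graph, then it can be made isotopic to that graph by crossing changes with itself. These take place along arcs, which can be chosen to miss $R$. They therefore preserve the homotopy class of the first graph in the complement of $R$.

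\subsection{Step 1: a slice link}\label{sub:slice}
For later use we do this step for all $n\geq 1$. Let $Z_1$ be the boundary connected sum of $m+d$ copies of $S^1\times D^{n+2}$. The group $\pi_1(\partial Z_1)=\pi_1(Z_1)$ is free on $x_1,\dots,x_m,a_1,\dots,a_d$.

Attach $m$ two-handles that cancel the one-handles $x_1,\dots,x_m$, and let $R$ be the union of their belt spheres. Next choose disjoint circles in $\partial Z_1$, away from these handles, that represent the relators $xa_ix^{-1}(a_i^2[y_0,y_i])^{-1}$. Once the $x_j$ are killed, the $i$-th relator becomes $a_i^{-1}$. So in the new boundary the circles are homotopic to standard circles that cancel the remaining one-handles. We can assume that they are isotopic to the standard circles. This is automatic for $n\geq2$, and for $n=1$ it follows from the fact above. Attaching $d$ further two-handles along them, with any framings, gives the ball $D^{n+3}$.

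The belt spheres of all $m+d$ two-handles form a link $\widehat R\subset S^{n+2}$ that contains $R$. Its exterior $E_{\widehat R}$ is the exterior of the attaching circles in $\partial Z_1$. Hence $\pi_1(E_{\widehat R})$ surjects onto the free group $\pi_1(Z_1)$, and $\widehat R$ is a homology boundary link.

Let $Z$ be the union of $Z_1$ with only the last $d$ two-handles. It is the exterior in $D^{n+3}$ of the cocores of the first $m$ two-handles, and these are slice discs for $R$. Thus $\partial Z=M_R\supset E_{\widehat R}$. The manifold $Z$ is homotopy equivalent to the presentation complex of~\eqref{eq:G}, and the meridians of $R$ represent $x_1,\dots,x_m$.

\subsection{Step 2: prescribing the equivariant linking matrix}
Now let $n=1$. The matrix that we realise is
\[
A=\begin{pmatrix}\Delta&1\\1&2\end{pmatrix},\qquad\text{where }\ \Delta=\sum_{\eta\in\cE_h}(2-\eta-\eta^{-1})\in\Z[G].
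\]

\begin{proposition}\label{prop:hopf}
There is a framed link $K_1\cup K_2\subset E_{\widehat R}$ with the following properties.
\begin{enumerate}
\item In $S^3$ it is a Hopf link with framings $0$ and $2$.
\item Both components are null-homotopic in $E_{\widehat R}$.
\item Let $T$ be obtained from $Z$ by attaching two-handles along $K_1\cup K_2$. The cores of these handles extend to spheres $S_1,S_2\subset T$ whose intersection matrix over $\Z[G]$ is $A$. The sphere $S_2$ is embedded and meets $S_1$ once. The sphere $S_1$ is immersed, with one double point for each $\eta\in\cE_h$, whose group element is $\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $\pi_1(E_{\widehat R})\to G$ is onto, so we can represent the elements of $\cE_h$ by the circles of an embedded wedge in $E_{\widehat R}$. After crossing changes, the wedge is isotopic in $S^3$ to a planar one. A regular neighbourhood $N\subset E_{\widehat R}$ of it is then a standard handlebody in $S^3$. It is a boundary connected sum of unknotted solid tori $N_\eta$, one for each $\eta\in\cE_h$.

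In each $N_\eta$ take an untwisted Whitehead double of the core, and let $K_1\subset N$ be the connected sum of these curves. Thus $K_1$ is obtained from a small unknot by banding it, along each $\eta$, to one of its own meridians, as in~\cite[Section~5.2]{CPP}. In $S^3$ it is a connected sum of unknots, hence unknotted. Give it framing $0$, and let $K_2$ be a small meridian of $K_1$ with framing $2$. This gives (1).

Undoing each clasp by one crossing change turns $K_1$ into a curve that bounds a disc in $N$. This gives (2), and so $\pi_1(T)=G$. Push the small disc bounded by $K_2$ slightly into a collar of $\partial Z$, and perform the null-homotopy of $K_1$ deeper in the collar. Adding the cores of the handles gives spheres $S_2$ and $S_1$ with the stated intersection points.

Choose the clasps so that all double points of $S_1$ are negative. The equivariant intersection number of $S_1$ with itself is then $-\sum_\eta(\eta+\eta^{-1})$ plus an integer. Its augmentation is the framing $0$, so it equals $\Delta$. With suitable basings and orientations the other entries are $1$ and $2$.
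\end{proof}

Surgery on $K_1\cup K_2$ turns $S^3$ into $S^3$ again. Let $L\subset\widehat L$ be the images of $R\subset\widehat R$. The surgery curves have linking number zero with each component of $R$, so the zero framings are preserved and $\partial T=M_L$. The group $H_1(M_L)$ is generated by the $m$ meridians, and these map to a basis of $H_1(T)$. Hence $H_1(M_L)\to H_1(T)$ is an isomorphism.

By (2), the trace of the surgery from $E_{\widehat R}$ to $E_{\widehat L}$ has fundamental group $\pi_1(E_{\widehat R})$. This trace is also built from $E_{\widehat L}\times[0,1]$ by attaching two-handles. Therefore $\pi_1(E_{\widehat L})$ surjects onto $\pi_1(E_{\widehat R})$, and so onto a free group of rank $m+d$. This proves Theorem~\ref{thm:realisation}(1).

\subsection{Step 3: solvability and signatures}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm:realisation}]
We have $T\simeq Z\vee S^2\vee S^2$, so $S_1$ and $S_2$ form a basis of $H_2(T)$. Resolve the double points of $S_1$ to obtain an embedded surface $\Sigma_1$ of square zero. The image of its fundamental group is generated by $\cE_h\subset G^{(h)}$. Take an oppositely oriented parallel copy of $\Sigma_1$, resolve its intersection point with $S_2$, and call the result $\Sigma_2$. This surface represents $[S_2]-[S_1]$, has square zero, and meets $\Sigma_1$ once. Its fundamental group also maps into $G^{(h)}$. Hence $L$ is $h$-solvable, which proves (2).

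Let $\psi\colon\wt G\to\Gamma$ be as in (3). Applying Corollary~\ref{cor:local}(3) to $Z$ and the wedge of the circles $x_1,\dots,x_m$ shows that $H_2(\wt Z;\cK)=0$. So the $2p$ lifts of $S_1$ and $S_2$ form a basis of $H_2(\wt T;\cK)$. The entries of $A$ lie in $\Z[\wt G]$, so the intersection form is the orthogonal sum of the matrices $\psi(x^lAx^{-l})$ for $0\leq l<p$.

Put $\Delta_l=\psi(x^l\Delta x^{-l})$. Replacing $S_1$ by $S_1-\frac12S_2$ makes the $l$-th block diagonal, with entries $\Delta_l-\frac12$ and $2$. Therefore
\[
\sigma^{(2)}(\wt T,\psi)=\sum_{l=0}^{p-1}\Big(1-\sign\big(\tfrac12-\Delta_l\big)\Big),
\]
and every summand is nonnegative. If $\psi(x^l\eta x^{-l})=1$ for all $\eta\in\cE_h$, then $\Delta_l=0$ and the $l$-th summand vanishes. Otherwise $\Delta_l$ has trace at least $2$, so $\frac12-\Delta_l$ has negative trace, and the $l$-th summand is positive by Lemma~\ref{lem:trace}. This proves (3).
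\end{proof}

\section{Application to links of higher dimension}\label{sec:high}

Let $n=2q-1$ with $q\geq2$, and put $\delta=(-1)^{q+1}$. The intersection forms are now $\delta$-Hermitian. Set $\kappa=1$ if $\delta=1$ and $\kappa=\sqrt{-1}$ if $\delta=-1$, so that multiplication by $\kappa$ makes them Hermitian. For $\delta=-1$, the resulting $L^2$-signatures of manifolds all vanish, because complex conjugation carries the form to its negative. To treat both signs at once we twist by a character.

\subsection{Twisted signatures}
Let $N$ be a $(2q+2)$-manifold, let $\psi\colon\pi_1(N)\to\Gamma$ be a homomorphism to a PTFA group, and let $\omega$ be a character of $\pi_1(N)$ whose values are $p^2$-th roots of unity. Let $g\in\pi_1(N)$ act on $\cK$ by $\omega(g)\psi(g)$. Define $\sigma^{(2)}_\omega(N,\psi)$ to be the $L^2$-signature of $\kappa$ times the intersection form on $H_{q+1}(N;\cK)$.

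\begin{proposition}\label{prop:twisted}
Let $Y=T\cup W$ be a $(2q+2)$-manifold as in Lemma~\ref{lem:comparison}, and let $\omega$ be a character of $\pi_1(Y)$ whose values are $p^2$-th roots of unity. If $\psi_0,\psi_1\colon\pi_1(\wt Y)\to\Gamma$ agree on $\pi_1(\partial\wt Y)$, then $\sigma^{(2)}_\omega(\wt T,\psi_0)=\sigma^{(2)}_\omega(\wt T,\psi_1)$.
\end{proposition}

\begin{proof}
We check the ingredients in the proof of Proposition~\ref{prop:signature}. The complex homology of $(\wt Y,\wt T)$ twisted by $\omega$ is the sum over $j$ of the homologies of $(Y,T)$ twisted by $\omega\zeta^{j\epsilon}$. These vanish by Lemmas~\ref{lem:admissible}(1) and~\ref{lem:contraction}. Apply Lemmas~\ref{lem:admissible}(3) and~\ref{lem:contraction} to the $\omega$-twisted chain complex over $\C[\Gamma]$ to get $H_*(\wt Y,\wt T;\cK)=0$.

The usual Poincar\'e duality arguments over the skew field $\cK$ show that the Witt class of the intersection form is additive under gluing and is a bordism invariant of closed manifolds. So $\sigma^{(2)}_\omega$ is additive, and it defines a homomorphism $\Omega^{\mathrm{STop}}_{2q+2}(B\Gamma\times B(\Z/p^2))\to\R$. This bordism group is rationally isomorphic to $\Omega^{\mathrm{SO}}_{2q+2}(B\Gamma)$, so the homomorphism is determined by its values on smooth manifolds with trivial $\omega$. For $\delta=1$ these values are the ordinary signatures, by Atiyah's $L^2$-index theorem~\cite{Ati}. For $\delta=-1$ they are zero. In both cases $\sigma^{(2)}_\omega$ vanishes on the double of $\wt Y$, and the proposition follows.
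\end{proof}

\subsection{The links}
In place of Proposition~\ref{prop:hopf} we use Wall's realisation construction~\cite[proof of Theorem~5.8]{Wal}; see also~\cite[Section~1]{CS}. Let $X$ be a connected smooth $(2q+1)$-manifold with $q\geq2$, and let $Q$ be any square matrix over $\Z[\pi_1(X)]$. The construction attaches $(q+1)$-handles to $X\times[0,1]$ along null-homotopic spheres in the interior of $X\times\{1\}$, and produces a normal cobordism with quadratic form $Q$. Its intersection matrix is $Q+\delta\overline Q^T$. No nonsingularity hypothesis is needed for this.

\begin{proof}[Proof of Theorem~\ref{thm:high}]
For an integer $c$, put $\beta(t)=c(t-t^2)$ and $f(t)=\beta(t)+\delta\beta(t^{-1})$. Writing $\vartheta=2\pi/p$, the number $\kappa f(\zeta)$ is $2c(\cos\vartheta-\cos2\vartheta)$ if $\delta=1$, and $2c(\sin2\vartheta-\sin\vartheta)$ if $\delta=-1$. Since $p\geq5$, we can choose $c$ so that $\kappa f(\zeta)>1$. Let $\gamma=y_0y_1\cdots y_{p-1}$, let $\cE=\{\gamma\}\cup\gamma\cE_1$, and set
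\[
Q=\bigoplus_{\eta\in\cE}\begin{pmatrix}\beta(\eta)&1\\0&\beta(\eta)\end{pmatrix}.
\]

Take $R\subset\widehat R$ and $Z$ from Subsection~\ref{sub:slice}. Lift the elements of $\cE$ to $\pi_1(E_{\widehat R})$, apply Wall's construction to $E_{\widehat R}$ and $Q$, and let $T$ be the union of $Z$ with the new handles. The same handles, attached to $D^{2q+2}$, give a $q$-connected parallelisable manifold whose quadratic form is the augmentation of $Q$. This form is hyperbolic, so the boundary is the standard sphere~\cite{KM}. Let $L\subset\widehat L$ be the images of $R\subset\widehat R$ in this sphere.

As $q\geq2$, the surgeries do not change fundamental groups. So $\widehat L$ is a homology boundary link with $m+d$ components, $\pi_1(T)=G$, and $\partial T=M_L$ includes into $T$ by an isomorphism on $H_1$.

Suppose that $L$ is concordant to a sublink of a homology boundary link with $m+k$ components, where $k<d$. Take $Y=T\cup W$ from Lemma~\ref{lem:comparison}, and take $\psi_0,\psi_1$ from the case $h=1$ of Theorem~\ref{thm:algebra}, with $\psi_0(\gamma)=1$. Let $\omega$ be the character of $H_1(Y)=H_1(G)$ that sends $y$ to $e^{2\pi\sqrt{-1}/p^2}$ and the other $x_j$ to $1$. Then $\omega(\eta)=\zeta$ for all $\eta\in\cE$.

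Since $Z$ has the homotopy type of a $2$-complex, the lifts of the new handles give a basis of $H_{q+1}(\wt T;\cK)$. For $\psi\in\{\psi_0,\psi_1\}$, the intersection form multiplied by $\kappa$ is the orthogonal sum of the $p|\cE|$ blocks
\[
\begin{pmatrix}\kappa f(\zeta g)&\kappa\\ \delta\kappa&\kappa f(\zeta g)\end{pmatrix},\qquad g=\psi(x^l\eta x^{-l}),\quad \eta\in\cE,\quad 0\leq l<p.
\]
If $g=1$, then the block is a positive definite complex matrix and has signature $2$. If $g\neq1$, then also $g^2\neq 1$, so the diagonal entries have trace zero. By Lemma~\ref{lem:trace} the $L^2$-signature of the block is then less than $2$.

Each $x^l\eta x^{-l}$ is congruent to $\gamma$ modulo $\wt G^{(1)}$, so $\psi_0$ kills all of these elements. On the other hand $\psi_1$ does not kill all of $\cE$, since it does not kill all of $\cE_1$. Hence
\[
\sigma^{(2)}_\omega(\wt T,\psi_1)<2p|\cE|=\sigma^{(2)}_\omega(\wt T,\psi_0),
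\]
contradicting Proposition~\ref{prop:twisted}.
\end{proof}

\section{Open questions}\label{sec:questions}

Theorem~\ref{thm:main} shows that no bound on the number of added components can hold, even up to concordance. It does not settle the following question, which goes back to~\cite{Coc,LevClosure}, since all of our examples are sublinks of homology boundary links.

\begin{question}
Is every link in $S^3$ with vanishing Milnor invariants concordant to a sublink of a homology boundary link?
\end{question}

Our obstruction is topological, so it also leaves a smooth version of the problem untouched.

\begin{question}
Is every topologically slice link in $S^3$ smoothly concordant to a homology boundary link?
\end{question}

\end{document}
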